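# Property (T) for Handlebody Groups of Large Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a three-dimensional handlebody has Kazhdan's property (T) once the genus is sufficiently large. The number of marked disks may grow linearly with the genus. In particular, every finite index subgroup has finite abelianization. The proof glues the handlebody along a high-dimensional cubical graph and integrates a harmonic cocycle one gluing at a time. The central step shows that the result does not depend on the chosen decomposition.

**Contents.** 1. Introduction and summary. 2. Cuts, windows and strips. 3. Orthogonality in infinite genus. 4. The integration theorem for cocycles. 5. The proof of property (T). 6. Applications.

## 1. Introduction and summary

This article concerns affine isometric actions of handlebody groups on Hilbert spaces. Let $H_{g,n}$ be the oriented handlebody of genus $g$ with $n$ disks marked in its boundary, and let $\mathrm{Map}(H_{g,n})$ be its mapping class group relative to these disks. A finitely generated group has *property (T)* if all its affine isometric actions on Hilbert spaces have fixed points [BHV].

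**Theorem 5.4.** *There is a number $g_0$ such that $\mathrm{Map}(H_{g,n})$ has property (T) whenever $g\ge g_0$ and $0\le n\le g/16$.*

**Corollary 6.1.** *In this range, every finite index subgroup of $\mathrm{Map}(H_{g,n})$ has finite abelianization.*

Some bound on the genus is needed: in genus two and three, handlebody groups virtually surject onto $\mathbb Z$. Our argument uses a limit and gives no value for $g_0$. We make no claim for $4\le g<g_0$.

**Relation to earlier work.** General references for handlebody groups are [Hen, AHHW]. Even Corollary 6.1 was unknown in every genus $g\ge4$. The closest work is that of Holden [Hol], who records this question as open. She shows that meridian multitwists vanish rationally in the abelianization of a finite index subgroup, and she proves finiteness for special classes of subgroups. Nowak [Now] obtains property (T) for certain quotients of surface mapping class groups.

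The quotient $\mathrm{Out}(F_g)$ of the handlebody group has property (T) for $g\ge4$ [KNO, KKN, Nit1], but this says nothing about the infinitely generated kernel. For large rank there are computer-free proofs by Nitsche [Nit2] and Fournier-Facio, Sauer and Schesler [FSS]. The arguments of [KKN, Nit2] use a symmetric group that permutes the generators. This is unavailable here, since the handles of a handlebody can only be braided.

We borrow two ideas from this literature: taking a limit of harmonic cocycles [Nit2], and the positivity of the terms in a squared Laplacian that come from commuting generators [Oz, KKN]. Proposition 3.1 is modeled on independence properties of representations of infinite permutation groups, see [Tsa].

**Handlebodies as glued objects.** Our use of gluing resembles that in the classification of ansular functors by Müller and Woike [MW], which rests on Giansiracusa's description of handlebodies as the modular envelope of their genus zero part [Gia]. A handlebody may be glued along *any* graph of the right genus. A quantity computed piece by piece is intrinsic once it survives the elementary changes of decomposition.

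In [MW], compatibility with gluing is an axiom on the representations. We start from an arbitrary cocycle, so we cannot apply their theorem, and we have to derive a gluing law. The freedom of choosing the graph is what makes this possible.

**The plan of the proof.** We choose as our graph a large cube in $\mathbb Z^{12}$. A failure of property (T) then gives a harmonic cocycle on an infinite handlebody.

In dimension twelve, a random ray rarely meets a given region. Using the braiding of handles, we deduce that the values of the cocycle are almost fixed by the infinite genus group along such a ray (Proposition 5.3).

Vectors fixed by such a group obey a gluing law (Proposition 3.1). With it we integrate the cocycle over any compact handlebody, one cut at a time, independently of the decomposition (Theorem 4.3).

For a box, this gives a Poincaré inequality with a constant independent of the size. Harmonicity gives an inequality of Caccioppoli type. Together they force exponential growth of the energy, which is impossible in $\mathbb Z^{12}$.

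## 2. Cuts, windows and strips

Handlebodies are connected and oriented, and their marked disks are called *spots*. We draw everything on the *surface* of a handlebody, which is its boundary minus the spots. A properly embedded disk is recorded by its boundary, a *meridian*. For a subsurface $U$, we write $\Gamma(U)$ for the group of handlebody mapping classes with compact support in $U$.

We use the following standard facts [FM, Hen].

- *Change of coordinates.* Two compact handlebodies with the same genus and the same spots are diffeomorphic relative to the spots. Hence configurations that can be cut up in the same way differ by a mapping class.
- *Birman sequence.* Forgetting a spot $p$ is a surjection. Its kernel is generated by the central twist $T_p$ about $p$ and by the pushes of $p$ along loops. Modulo $T_p$, it is the fundamental group of the surface with $p$ filled in.
- *Generation.* The groups $\mathrm{Map}(H_{g,n})$ are finitely generated, and $\mathrm{Map}(H_{g,0})$ has finite abelianization for $g\ge3$ [Waj].
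- *Disk surgery.* Any two non-separating disks are joined by a sequence of non-separating disks in which consecutive ones are disjoint. Indeed, surgery along an outermost arc produces two disks whose classes mod 2 add up to the original class.

**Definition 2.1.** A *cut* $c$ in a handlebody $O$ is one of the following:

- (a) an arc on the surface that joins two different spots;
- (b) a non-separating disk;
- (c) a non-separating disk $D$ together with an arc $\mu$ from a spot to $\partial D$.

We write $O\setminus c$ for the handlebody obtained by cutting. Case (a) merges two spots, case (b) creates two spots, and case (c) is (b) followed by (a).

A *summand* is a compact subhandlebody $W$ without spots that is cut off by one disk, its *frontier*. Collapsing it gives a handlebody $O/W$.

An arc in $W$ with ends on the frontier is *longitudinal* if it crosses some meridian exactly once. It is *meridional* if it bounds a non-separating disk together with an arc in the frontier. By change of coordinates, two arcs of the same type with the same ends differ by an element of $\Gamma(W)$.

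**Definition 2.2.** A summand $W$ is a *window* for $c$ if:

- $c$ meets $W$ in one arc, which is longitudinal in case (a), and is meridional and part of the boundary of the disk in cases (b) and (c);
- $c$ descends to a cut $c/W$ of the same kind in $O/W$.

The pair $(O,c)$ is recovered from $(O/W,c/W)$ by inserting $(W,W\cap c)$ at a point of the cut. Conversely, such an insertion always produces a cut. Change of coordinates therefore gives two facts.

**(W1)** The group $\Gamma(O\setminus c)$ acts transitively on the windows of a given genus.

**(W2)** If enough genus is available, a sequence of successive cuts has any prescribed finite collection of disjoint windows, each meeting only its own cut. These can be collapsed simultaneously. A single cut has a window of genus two as soon as $O$ has genus at least three.

**Lemma 2.3.** *If $O$ has genus at least four and $W$ is a window of genus at least two for $c$, then $\Gamma(O)$ is generated by $\Gamma(O\setminus c)$ and $\Gamma(W)$.*

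*Proof.* Let $G$ be the subgroup they generate. We prove cases (a) and (b) already in genus three.

*Case (b).* Consider the graph of oriented non-separating disks, with an edge between two disks if they are disjoint and jointly non-separating. It is connected by disk surgery. Indeed, if two disjoint disks jointly separate, then one side has positive genus and contains a common neighbor.

The stabilizer of $c$ is $\Gamma(O\setminus c)$, and it is transitive on the neighbors of $c$. Some $g\in\Gamma(W)$ moves $c$ to a neighbor: replace $c\cap W$ by a disjoint meridional arc that also passes through a second handle. Hence $G=\Gamma(O)$.

*Case (a).* Let $p$ be a spot at one end of $c$, and let $F$ be the surface with $p$ filled in. Modulo $T_p$, the pushes of $p$ act simply transitively on the arcs from $p$ to the other end of $c$. It therefore suffices, modulo $T_p$, to show that $G$ contains all pushes.

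Choose $g\in\Gamma(W)$ that makes $c$ pass over a second handle. Then $gc$ is the image of $c$ under the push along a simple loop that crosses a meridian once. So this push lies in $G\langle T_p\rangle$. Conjugation by $\Gamma(O\setminus c)$ gives all such loops, and they generate $\pi_1(F)$. Thus $G\langle T_p\rangle=\Gamma(O)$.

Since $T_p$ is central, $G$ contains the commutator subgroup. Twists about non-separating meridians are conjugate, so a lantern relation among seven of them shows that they lie in the commutator subgroup. A second lantern, with $p$ as one of its boundary curves, shows the same for $T_p$.

*Case (c).* Let $\gamma$ be the arc that starts at the spot, runs around $\mu\cup\partial D$ and returns. Then $O\setminus c=O\setminus\gamma$. As in case (b), choose $g\in\Gamma(W)$ such that $g\gamma$ can be pushed off $\gamma$ on the side facing away from $D$, and is non-separating in $O\setminus D$.

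The arc $\mu$ is a cut of kind (a) in $(O\setminus D)\setminus g\gamma$. Choose a window of genus two for it there. The group of this window lies in $g\Gamma(O\setminus c)g^{-1}\subset G$. Case (a) gives $\Gamma(O\setminus D)\subset G$, and case (b) finishes the proof. ∎

**Lemma 2.4.** *If $O$ has genus at least four, every homomorphism $\Gamma(O)\to\mathbb R$ vanishes.*

*Proof.* It vanishes on each $T_p$, as just shown. The pushes of $p$ along simple loops crossing a meridian once are conjugate modulo $T_p$. There are two such loops whose product is again one, so the homomorphism vanishes on all pushes. It therefore descends to $\mathrm{Map}(H_{g,0})$, which has finite abelianization. ∎

We now pass to infinite genus. A *strip* is a properly embedded, parametrized copy of $[0,\infty)\times[0,1]$ with a solid torus summand $T_k$ attached in the $k$-th square. Fix a strip $R$. In its interior, fix two disjoint periodic substrips $R^1$ and $R^2$ that contain the tori $T_{3k+1}$ and $T_{3k+2}$, respectively. The remaining tori are *spare*.

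Let $O_0$ be $R$ with the collar of a spot attached along the left edge. A *long handlebody* is obtained by gluing a compact handlebody to this spot.

We discard the non-compact boundary line. A long handlebody is then exhausted by compact *truncations*, each with one additional spot $\infty$. A ray from a spot to infinity counts as a cut of kind (a). In particular, $R$ is $O_0$ cut along a ray. Lemmas 2.3 and 2.4 carry over by truncation.

A *finger* is an arc in the first square of a strip that has both ends on the left edge and passes once through $T_1$, longitudinally or meridionally. A strip $V$ is *dual* to $c$ if $c\cap V$ is a finger and the first square is a window for $c$. It is *straight* if it agrees with $R^1$ or $R^2$ outside a compact set, up to a shift of the numbering.

**Lemma 2.5.** *Let $c$ be a compact cut in a long handlebody $O$.*

1. *There are straight strips dual to $c$ with either tail. If $c'$ is a compact cut of $O\setminus c$, there are disjoint straight strips $V,V'$ such that $V$ is dual to $c$ and misses $c'$, and $V'\subset O\setminus c$ is dual to $c'$. If the two cuts can be made in either order, these strips are dual to them in both orders.*
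2. *If $V,V'$ are straight strips dual to $c$ with different tails, then $kV'$ is disjoint from $V$ for some $k\in\Gamma(O\setminus c)$.*

*Proof.* (1) Choose windows of genus one by (W2), and join them to the two tails. The first joining arc is a cut of kind (a) in a truncation, so its complement is connected and contains the second.

(2) Choose a truncation outside of which both strips are standard. Thanks to the spare tori, we may assume that the complement of $V$ in it has much larger genus than the part of $V'$ in it.

Collapsing the tori of $V$ leaves a cut of kind (a) from $c$ to $\infty$. So (W2) provides a window for $c$ that misses $V$ and has the genus of that part of $V'$. Join it to the tail of $V'$, avoiding $c\cup V$ and leaving $c$ on the same side as $V'$ does. This gives a dual strip $V''$ disjoint from $V$.

After collapsing, both $V'$ and $V''$ become arcs from the same side of the cut to the same point of $\infty$. Change of coordinates gives $k$ with $kV'=V''$. ∎

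## 3. Orthogonality in infinite genus

Let $O$ be a long handlebody, and let $\Gamma(O)$ act orthogonally on a real Hilbert space $\mathcal H$. Write $\mathcal H^U$ for the space of vectors fixed by $\Gamma(U)$, and $P_U$ for the orthogonal projection onto it. Our gluing law says that a large window detects everything that is lost by a cut.

**Proposition 3.1.** *Let $c$ be a cut and $\varphi\in\mathcal H^{O\setminus c}$. Then $P_W\varphi\to P_O\varphi$ as the genus of the window $W$ tends to infinity. In particular, $P_V\varphi=P_O\varphi$ for every strip $V$ dual to $c$.*

*Proof.* By (W1), the norm $\rho_h=\|P_W\varphi\|$ depends only on the genus $h$ of $W$. Every window lies in one of larger genus, so $\rho_h$ decreases to a limit $\rho$. For nested windows of genus $h\le h'$,
$$\|P_W\varphi-P_{W'}\varphi\|^2=\rho_h^2-\rho_{h'}^2.\tag{3.1}$$
It suffices to prove $\rho=\|P_O\varphi\|$.

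By (W2), choose disjoint windows $T$ and $W'$ of genus one and two. Extend $T$ to a strip $V$ dual to $c$ that misses $W'$. We can arrange that the complement $A$ of $c\cup V$ is connected and contains infinitely many spare tori, if necessary by leading $V$ over one of them.

Let $W_h$ consist of the first $h$ squares of $V$, and put $L=P_V\varphi=\lim P_{W_h}\varphi$. Then $\|L\|=\rho$, so we must show that $L$ is fixed by $\Gamma(O)$. We have two sources of invariance.

- (i) $\Gamma(A)$ fixes $L$, because it fixes $\varphi$ and commutes with $\Gamma(V)$.
- (ii) If $Z$ is compact and $Z\cup W_h$ lies in a window for every $h$, then $\Gamma(Z)$ fixes $L$. This follows from (3.1).

Let $c^-$ be obtained from $c$ by replacing the finger with an arc just outside the left edge of $V$. This is a cut of the same kind, and $W'$ is a window for it. Joining $W'$ to $W_h$ along a segment of $c$ gives a window for $c$, so $\Gamma(W')$ fixes $L$ by (ii). By Lemma 2.3, it remains to treat $\Gamma(O\setminus c^-)$.

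Join the spots of $O\setminus c^-$ in a chain, and the last one to infinity, by disjoint arcs in $A$. Lead each arc longitudinally through its own summand of genus two in $A$. Cutting along all these arcs gives a handlebody $V^+\supset V$ without spots.

By Lemma 2.3, $\Gamma(O\setminus c^-)$ is generated by $\Gamma(V^+)$ and the groups of these summands. The latter fix $L$ by (i). The truncations of $V^+$ are summands of $O$ that meet $c$ in the finger, and collapsing one of them turns $c$ into $c^-$. They are therefore windows for $c$, and $\Gamma(V^+)$ fixes $L$ by (ii). ∎

Next we spread a finger randomly along a strip. Fix its type. For $I\subset\{1,\dots,n\}$, let $\alpha_{I,n}$ be the following arc. It starts at the left edge and runs to the right above the tori. It dips down to pass through $T_k$, with the given type, exactly for $k\in I\cup\{n+1\}$. It then returns along the top. The finger is $\alpha_{\emptyset,0}$.

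The arcs $\alpha_{I,k-1}$, $\alpha_{I,k}$ and $\alpha_{I\cup\{k\},k}$, for $I\subset\{1,\dots,k-1\}$, differ only in the squares $k$ and $k+1$. There they are arcs of the same type. Hence there are elements $u_k^0,u_k^1$ supported in these squares with
$$u_k^0\alpha_{I,k-1}=\alpha_{I,k},\qquad u_k^1\alpha_{I,k-1}=\alpha_{I\cup\{k\},k}.$$
We take them to be translates of $u_1^0$ and $u_1^1$, fixed once and for all. In the group algebra, put
$$A_k=\tfrac12(u_k^0+u_k^1),\qquad M_n=A_n\cdots A_1,\qquad M_0=1.$$

**Lemma 3.2.** *Let $V$ be dual to $c$ and $\varphi\in\mathcal H^{O\setminus c}\ominus\mathcal H^O$. Then the $2^n$ vectors $u_n^{\varepsilon_n}\cdots u_1^{\varepsilon_1}\varphi$ are pairwise orthogonal. In particular, $\|M_n\varphi\|=2^{-n/2}\|\varphi\|$.*

*Proof.* Index the vectors by $I=\{k:\varepsilon_k=1\}$. Then $\varphi_I\in\mathcal H^{O\setminus c_I}\ominus\mathcal H^O$, where $c_I$ is $c$ with the finger replaced by $\alpha_{I,n}$.

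Suppose $k\in I\setminus J$. Join $T_k$, along the bottom of the strip, to arbitrarily many tori beyond $T_{n+1}$. This gives a summand $W$ that is disjoint from $c_J$. It is a window for $c_I$, because the collapsed cut still passes through $T_{n+1}$. Hence $\langle\varphi_I,\varphi_J\rangle=\langle P_W\varphi_I,\varphi_J\rangle$, which tends to zero by Proposition 3.1. ∎

## 4. The integration theorem for cocycles

Let $b:\Gamma(O)\to\mathcal H$ be a cocycle, so $b(gh)=b(g)+gb(h)$. Throughout this section we assume that $b$ is bounded on the translates along $R$ of any fixed element of $\Gamma(R)$.

For $\alpha=\sum a_gg$ with $\sum a_g=0$, put
$$[\alpha,\eta]=\sum_g a_g\langle b(g^{-1}),\eta\rangle .$$
The cocycle identity gives $[\alpha\beta,\eta]=[\alpha,\beta\eta]$ for every $\beta$ in the group algebra.

Suppose that $\eta$ is fixed by the group of a long handlebody $U$. Then $g\mapsto\langle b(g),\eta\rangle$ is a homomorphism on $\Gamma(U)$, so Lemma 2.4 gives
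$$[g-1,\eta]=0\qquad(g\in\Gamma(U)).\tag{4.1}$$

Let $V$ be a straight strip with a chosen finger type. Then the norms $\|b(u_n^\varepsilon)\|$ are bounded. Call a vector $\psi$ *$V$-mixing* if $\|M_n\psi\|=O(2^{-n/2})$. Such vectors form a linear space, on which we define
$$X_V(\psi)=\lim_n\,[1-M_n,\psi]=\sum_{n\ge1}[1-A_n,M_{n-1}\psi].\tag{4.2}$$

This functional has two formal properties. First, for $g\in\Gamma(O)$,
$$X_{gV}(g\psi)=X_V(\psi)+[g-1,\psi].\tag{4.3}$$
Indeed,
$$[1-gM_ng^{-1},g\psi]=[g-1,\psi]+[1-M_n,\psi]+[1-g,M_n\psi],$$
and the last term tends to zero.

Second, if $V$ and $V'$ are disjoint and $\psi$ is mixing for both, then
$$X_V(\psi)=X_{V'}(\psi).\tag{4.4}$$
Indeed, $M_n$ and $M'_n$ commute, so
$$[1-M_n,\psi]-[1-M_n',\psi]=[1-M_n,M_n'\psi]-[1-M_n',M_n\psi]=O(n2^{-n/2}).$$

**Lemma 4.1.** *Let $c$ be a compact cut. The restriction $X_c$ of $X_V$ to $\mathcal H^{O\setminus c}\ominus\mathcal H^O$ is the same for all straight strips $V$ dual to $c$, and*
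$$\|X_c\|\le\sum_{n\ge1}2^{-(n-1)/2}\max_\varepsilon\|b(u_n^\varepsilon)\|.\tag{4.5}$$

*Proof.* The bound follows from (4.2) and Lemma 3.2. Suppose $V,V'$ have different tails, and take $k$ from Lemma 2.5(2). Then $X_V=X_{kV'}$ by (4.4), and $X_{kV'}=X_{V'}$ by (4.3) and (4.1). Two strips with the same tail are compared through one with the other tail. ∎

Now write $O=O_0\cup C$, where the compact handlebody $C$ is glued along a spot $\partial_0$. Assume that $C$ has at least one further spot; we call the further spots *free*.

A *decomposition* is a chain $O_0\subset\dots\subset O_N=O$ with $O_{j-1}=O_j\setminus c_j$ up to isotopy, where each $c_j$ is a cut of kind (a) or (b) in $C$ and arcs end on free spots. If $C$ has genus $g$ and $s$ spots, then $N=3g+s-2$. Every sequence of such cuts can be completed to a decomposition.

A decomposition $\mathcal F$ defines a bounded functional $X^{\mathcal F}$ on $\mathcal H^{O_0}$. It is $X_{c_j}$ on $\mathcal H^{O_{j-1}}\ominus\mathcal H^{O_j}$, and it is zero on $\mathcal H^O$.

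**Proposition 4.2.** *The functional $X^{\mathcal F}$ does not depend on $\mathcal F$.*

*Proof.* We use induction on $N$. By the induction hypothesis, $X^{\mathcal F}$ depends only on the outermost cut $c_N$. Call two cuts *equivalent* if they give the same functional.

Let $c'$ be a cut of $O\setminus c$, put $O''=(O\setminus c)\setminus c'$, and choose $V,V'$ as in Lemma 2.5(1). Let $\psi\in\mathcal H^{O''}\ominus\mathcal H^O$. Proposition 3.1 gives $P_{O\setminus c}\psi=P_{V'}\psi$. So a decomposition ending in $O''\subset O\setminus c\subset O$ assigns to $\psi$ the value
$$X_{V'}(\psi-P_{V'}\psi)+X_V(P_{V'}\psi).\tag{4.6}$$

*Move 1: two disjoint cuts that can be made in either order are equivalent.* Put $\chi=\psi-P_V\psi-P_{V'}\psi$. The vector $P_V\psi=P_{O\setminus c'}\psi$ is $V'$-mixing, and so is $\psi-P_{V'}\psi$. Thus $\chi$ is $V'$-mixing, and by symmetry it is $V$-mixing. The value (4.6) equals
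$$X_{V'}(\chi)+X_{V'}(P_V\psi)+X_V(P_{V'}\psi).$$
By (4.4), this is symmetric in the two cuts.

*Move 2: two disjoint non-separating disks $D,D'$ that cobound a ball whose only other spot is a free spot $p$ are equivalent.* Let $\mu,\mu'$ join $p$ to $D,D'$ inside the ball, and apply (4.6) with $c=D$ and $c'=\mu$. The strip $V$ is dual to the cut $D\cup\mu$ of kind (c). So $\psi$ itself is $V$-mixing, and hence $\psi-P_{V'}\psi$ is mixing for both strips. By (4.4), the value (4.6) equals $X_{D\cup\mu}(\psi)$.

The same argument for $D'$ gives $X_{D'\cup\mu'}(\psi)$, with the same $O''$. Since $D'$ is obtained by sliding $D$ across $p$ along $\mu$, a strip dual to $D\cup\mu$ is also dual to $D'\cup\mu'$ after an isotopy. The two values therefore agree.

It remains to see that these moves connect all cuts.

Suppose that $C$ has positive genus. Every arc is equivalent to a disk by Move 1. By disk surgery, we need only compare disjoint disks $D,D'$. If they are jointly non-separating, Move 1 applies. Otherwise they cut off a piece that does not contain $\partial_0$. If this piece has positive genus, a non-separating disk in it is equivalent to both. If it is a ball, we pass its spots one at a time by Move 2.

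Suppose that $C$ has genus zero. With two free spots, all cuts are isotopic. With more, let $c,c'$ be intersecting arcs. Follow $c'$ from one end until it first meets $c$, and then follow $c$ to a spot different from the initial one. The new arc can be pushed off $c$ and meets $c'$ less often than $c$ does.

So we may assume that $c,c'$ are disjoint. Move 1 applies unless they join the same pair of spots. In that case, an arc from a third free spot to one of these two, chosen disjoint from $c\cup c'$, is equivalent to both. ∎

**Theorem 4.3 (Integration theorem).** *There is a vector $\xi\in\mathcal H^{O_0}$ with*
$$P_{O_0}b(g)=(g-1)\xi\qquad\text{for all }g\in\Gamma(C),$$
*and $\|\xi\|^2=\sum_j\|X_{c_j}\|^2$ for every decomposition.*

*Proof.* Let $\xi$ represent $X=X^{\mathcal F}$. The formula for its norm is immediate.

An element $g\in\Gamma(C)$ commutes with $\Gamma(O_0)$ and carries $\mathcal F$ to another decomposition. By (4.3) and (4.1),
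$$X^{g\mathcal F}(g\psi)=X^{\mathcal F}(\psi)+[g-1,\psi]\qquad(\psi\in\mathcal H^{O_0}).$$
Proposition 4.2 turns this into $\langle(g^{-1}-1)\xi,\psi\rangle=\langle b(g^{-1}),\psi\rangle$. ∎

## 5. The proof of property (T)

We now choose the graph. Fix handlebodies of genus four and five with $25$ spots each, of which $24$ are labeled by the directions $\pm e_i$ in $\mathbb Z^{12}$.

Given a box $X\subset\mathbb Z^{12}$, place one of these pieces $S_v$ at each vertex $v$ and glue along the edges. We call the result $S_X$, and the glued spots *necks*. The symbol $\lesssim$ denotes an inequality up to an absolute constant.

Order the vertices of a finite box by their $\ell^1$-distance from a vertex $v_0$. For $v\ne v_0$, let $Q(v)$ be the set of vertices obtained by moving any subset of the coordinates of $v$ one step towards $v_0$.

**Lemma 5.1.** *Adding $S_v$ to the earlier pieces reverses a bounded number of cuts of kinds (a) and (b). Each is also a cut of the part of the current handlebody that lies over $Q(v)$. If no side of $X$ is a point, then $\mathrm{Map}(S_X)$ is generated by the groups of the unit cubes in $X$.*

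*Proof.* The set $Q(v)\setminus\{v\}$ is connected, consists of earlier vertices, and contains all earlier neighbors of $v$. Cut all necks to these neighbors except one. Then cut the handles of $S_v$, and join its free spots by arcs.

The part over $Q(v)$ has genus at least four, so it contains a window of genus two for each of these cuts. Lemma 2.3 gives the last assertion. ∎

Choose a finite generating set for each type of unit cube. Their translates form a generating family $\mathcal S$. Write $s\sim t$ if the cubes of $s$ and $t$ share a vertex. Otherwise $s$ and $t$ commute.

We call a mapping class *local* if it is a translate of one from a fixed finite list. A local element is a word of bounded length in nearby generators.

For a cocycle $b$, put $v_s=b(s)+b(s^{-1})=(1-s^{-1})b(s)$.

**Proposition 5.2.** *Suppose that for arbitrarily large $m$, some group $\mathrm{Map}(S_X)$ with $X=\{1,\dots,m\}^{12}$ fails property (T). Then there are an infinite box $\Lambda\supset\mathbb N^{12}$, a choice of pieces, and a cocycle $b$ on $\Gamma(S_\Lambda)$ with the following properties. All generators satisfy $\|b(s)\|\le1$, with equality for one whose cube contains the origin. Moreover, for every $s\in\mathcal S$ and every finite $I\subset\mathcal S$,*
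$$\sum_{t}\|(t-1)b(s)\|^2\lesssim\sum_{t\sim s}\|b(t)\|^2,\tag{5.1}$$
$$\Big\|\sum_{s\in I}v_s\Big\|^2\lesssim\sum_{s\in I,\ t\notin I,\ s\sim t}\big(\|b(s)\|^2+\|b(t)\|^2\big).\tag{5.2}$$

*Proof.* A finitely generated group without property (T) has an orthogonal representation with non-zero reduced first cohomology [Sha, Theorem 6.1]. Projecting a cocycle orthogonally to the coboundaries, we get a non-zero cocycle with $\sum_tv_t=0$.

If $s$ and $t$ commute, then $(t-1)b(s)=(s-1)b(t)$, and hence
$$\langle v_s,v_t\rangle=\langle(1-t)b(s),(1-s)b(t)\rangle=\|(t-1)b(s)\|^2\ge0.$$
Now (5.1) follows from $\sum_t\langle v_s,v_t\rangle=0$. Similarly, (5.2) follows from
$$\Big\|\sum_{s\in I}v_s\Big\|^2=-\sum_{s\in I,\,t\notin I}\langle v_s,v_t\rangle .$$

Normalize so that $\max_s\|b(s)\|=1$, and move a maximizing cube to the origin. After reflecting coordinates and passing to a subsequence, the boxes and their pieces converge on every finite set to some $\Lambda\supset\mathbb N^{12}$.

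By Lemma 5.1, each compactly supported mapping class of $S_\Lambda$ is a word in $\mathcal S$. So the cocycles have an ultralimit. The inequalities pass to it, using finite partial sums in (5.1). ∎

Fix this limit cocycle. Put $B_r=\Lambda\cap[-r,r]^{12}$, let $I_r$ be the set of generators whose cubes lie in $B_r$, and define
$$E(r)=\sum_{s\in I_r}\|b(s)\|^2.$$
Then $1\le E(r)\lesssim r^{12}$ for $r\ge1$.

For each piece and each ordered pair of its necks, fix a rectangle with three solid tori running from the first neck to the second. We choose these rectangles so that they match under gluing. Every infinite self-avoiding path then carries a strip with its two substrips.

Choose $v_0\in B_r$ with first coordinate $r$. Choose a path $w_0=v_0+e_1,w_1,w_2,\dots$ with all steps in $\{e_1,\dots,e_{12}\}$. Let $R$ be the strip along this path, and let $O_0$ be its union with a collar of the neck between $v_0$ and $w_0$. Put $C=S_{B_r}$ and $P=P_{O_0}$. Since $\|b(s)\|\le1$, the assumption of Section 4 holds.

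**Proposition 5.3.**

1. *For every such choice, the vector $\xi$ of Theorem 4.3 satisfies*
$$\|\xi\|^2\lesssim\sum_{k\ge0}2^{-k/4}E(r+k).$$
2. *There is a function $\delta(r)\to0$ such that, for a suitable choice,*
$$\sum_{s\in I_r}\|(1-P)b(s)\|^2\le\delta(r)E(r+1).$$

*Proof.* (1) Decompose $C$ vertex by vertex as in Lemma 5.1, starting with $S_{v_0}$. Let $c$ be one of the cuts belonging to $v$, and let $Y$ be the part of the current handlebody over $Q(v)$. For $v=v_0$, use instead the part over $v_0$ and $w_0$.

Take a path that starts at an earlier neighbor of $v$, moves monotonically to $v_0$, and continues along $w_0,w_1,\dots$. For $v=v_0$, start at $w_0$. Let $V_0$ be the first substrip along this path. It is straight, and its initial segment is its only intersection with $Y$.

Choose a cut in $Y\setminus V_0$ of the same kind as $c$ and with the same ends, and extend a finger from it into $V_0$. By change of coordinates, the resulting cut is $g^{-1}c$ for some $g\in\Gamma(Y)$. There are only finitely many configurations, so $g$ is local.

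The strip $gV_0$ is dual to $c$. Its elements $u_n^\varepsilon$ are conjugates by $g$ of local elements at the $n$-th vertex of the path. Let $d(t,v)$ be the distance from the cube of $t$ to $v$. Then (4.5) gives
$$\|X_c\|\lesssim\sum_t2^{-d(t,v)/2}\|b(t)\|.$$
By Cauchy–Schwarz, $\|X_c\|^2\lesssim\sum_t2^{-d(t,v)/2}\|b(t)\|^2$. Each vertex contributes boundedly many cuts, and
$$\sum_{v\in B_r}2^{-d(t,v)/2}\lesssim2^{-d(t,B_r)/4}.$$
Summing over $v$ proves (1).

(2) Let $\eta=b(s)$. Let $a_n^2$ be the sum of $\|(t-1)\eta\|^2$ over the generators within a fixed, sufficiently large distance of $w_n$. By (5.1), $a_n\to0$. We claim that
$$\|(1-P)\eta\|\lesssim\sum_{n\ge0}(n+1)a_n.\tag{5.3}$$

Let $f\in\Gamma(R)$ be supported in the first $N$ squares. Let $u$ be the braid that moves the first $N$ solid tori past the next $M$. By naturality of the braiding, $ufu^{-1}$ is the translate of $f$ by $M$ squares. It has bounded length in generators that move off to infinity, so $\|(ufu^{-1}-1)\eta\|\to0$ as $M\to\infty$.

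The half twist exchanging $T_k$ and $T_{k+1}$ is local and occurs at most $k$ times in $u$. Therefore
$$\|(f-1)\eta\|\le2\|(u-1)\eta\|+o(1)\lesssim\sum_n(n+1)a_n+o(1),$$
with a constant independent of $f$. Since $P_R\eta$ lies in the closed convex hull of $\Gamma(R)\eta$, this proves (5.3) with $P_R$ in place of $P$.

Now $R$ is $O_0$ cut along a ray. As in (1), this ray has a dual strip whose elements $u_1^0,u_1^1$ are local and lie near $w_0$. Lemma 3.2 with $n=1$ gives
$$\sqrt2\,\|(1-P)P_R\eta\|=\|(u_1^1-u_1^0)P_R\eta\|\lesssim a_0+\|\eta-P_R\eta\|.$$
This proves (5.3).

Finally, choose $v_0$ uniformly among the at least $r^{11}$ possibilities, and choose the steps independently and uniformly. The probability that $w_n$ equals any given vertex is at most
$$p_n\lesssim\min\{r^{-11},(n+1)^{-11/2}\}.$$
The second bound is the usual estimate for multinomial probabilities. By (5.3), Cauchy–Schwarz and (5.1),
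$$\mathbb E\,\|(1-P)b(s)\|^2\lesssim\sum_n(n+1)^4\,\mathbb E\,a_n^2\lesssim\Big(\sum_n(n+1)^4p_n\Big)\sum_{t\sim s}\|b(t)\|^2.$$
The factor in parentheses tends to zero as $r\to\infty$, by dominated convergence. Sum over $s\in I_r$ and take a choice that does not exceed the expectation. ∎

**Theorem 5.4.** *There is a number $g_0$ such that $\mathrm{Map}(H_{g,n})$ has property (T) whenever $g\ge g_0$ and $0\le n\le g/16$.*

*Proof.* We first show that the cocycle of Proposition 5.2 cannot exist. Fix $0<\epsilon<1/20$ and a large number $r_0$. Since $E$ grows polynomially, $(1+\epsilon)^{-r'}E(r')$ attains its maximum on $r'\ge r_0$. Take a maximizer $r'$ and put $r=r'+1$. Then
$$E(r-1+k)\le(1+\epsilon)^kE(r-1)\qquad(k\ge0).$$

Choose the path as in Proposition 5.3(2). Part (1) of that proposition gives $\|\xi\|^2\lesssim E(r)$, and (5.2) gives
$$\Big\|\sum_{s\in I_r}v_s\Big\|^2\lesssim E(r+1)-E(r-1)\lesssim\epsilon E(r).$$

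For $s\in I_r$, Theorem 4.3 yields
$$\langle\xi,v_s\rangle=\langle(1-s)\xi,b(s)\rangle=-\|Pb(s)\|^2.$$
Consequently,
$$E(r)=-\Big\langle\xi,\sum_{s\in I_r}v_s\Big\rangle+\sum_{s\in I_r}\|(1-P)b(s)\|^2\lesssim\big(\sqrt\epsilon+\delta(r)\big)E(r).$$
For small $\epsilon$ and large $r_0$, this contradicts $E(r)\ge1$.

Hence $\mathrm{Map}(S_X)$ has property (T) for $X=\{1,\dots,m\}^{12}$, for all large $m$ and every choice of pieces. As the pieces vary, the genus of $S_X$ takes every value between
$$15m^{12}-12m^{11}+1\quad\text{and}\quad16m^{12}-12m^{11}+1.$$
For large $m$, consecutive ranges overlap, so every large genus $g$ occurs. The handlebody $S_X$ has at least $m^{12}\ge g/16$ spots. Forgetting spots is surjective, and property (T) passes to quotients. ∎

## 6. Applications

In this section, $g\ge g_0$ and $n\le g/16$.

**Corollary 6.1.** *Every finite index subgroup of $\mathrm{Map}(H_{g,n})$ has finite abelianization.*

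**Corollary 6.2.** *Every action of a finite index subgroup of $\mathrm{Map}(H_{g,n})$ on a tree has a fixed point.*

*Proof of both corollaries.* Property (T) passes to finite index subgroups. It implies finite abelianization and the fixed point property for trees [BHV, Sections 1.3, 1.7 and 2.3]. ∎

The last consequence concerns the representations classified in [MW].

**Corollary 6.3.** *Suppose that a space of conformal blocks of a complex linear ansular functor on $H_{g,n}$ carries an invariant positive definite Hermitian form. Then its restriction to any finite index subgroup of $\mathrm{Map}(H_{g,n})$ is locally rigid among all linear representations.*

*Proof.* The adjoint representation is unitary, so its first cohomology vanishes by property (T). Weil's criterion, that vanishing of this cohomology group implies local rigidity, gives the claim. ∎

The deformations excluded here need not come from ansular functors, and they need not be compatible with gluing.
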